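\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathcal C}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title[Universality for groups acting on $\mathbb R$-trees]
{Universality for finitely presented groups acting on $\mathbb R$-trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{20E08, 20F65, 20F10}


\begin{abstract}
We determine which constraints a finite presentation can impose on the
translation lengths of finitely many elements in actions on $\R$-trees.
Namely, a subset of a simplex is the set of length ratios of a filling
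tuple in some finitely presented group if and only if it is effectively
closed. We also show that the Bieri--Neumann--Strebel invariants of finitely
presented groups are exactly the effectively open subsets of spheres. In both
results the group can be chosen torsion-free and hyperbolic. It follows that
some hyperbolic group acts nontrivially on an $\R$-tree although none of its
nontrivial actions is computable, and that Serre's property (FA) is
$\Pi^0_2$-complete.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{translation length} of an isometry $g$ of an $\R$-tree $X$ is
$\ell(g)=\min_{x\in X}d(x,gx)$. The isometry is \emph{elliptic} if
$\ell(g)=0$ and \emph{hyperbolic} otherwise. An isometric action is
\emph{nontrivial} if it has no global fixed point. A group has property
(F$\R$) if it has no nontrivial action on an $\R$-tree, and property (FA) if
it has none on a simplicial tree. For example, $\Z^2$ acts on a line with the
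lengths of its two generators in any prescribed ratio, and the rational ratios
come from simplicial actions. This paper is concerned with the ratios that the
relations of a group can allow and forbid.

Many theorems on simplicial trees carry over to $\R$-trees. Thus Kapovich and
Weidmann~\cite{KW} proved that the acylindrical accessibility of
Sela~\cite{Se}, with the bound found by Weidmann~\cite{W}, persists for
$\R$-trees, and they needed no stability hypothesis. For stable actions such
agreement is explained by the Rips machine. A finitely presented group with a
nontrivial stable action splits~\cite{BF}, and the action is a limit of
simplicial ones~\cite{Gu1}; see \cite{Se,Gu2,Fi} for further structure
theorems. Without stability there has been no general description.
Shalen~\cite{Sh} asked whether (FA) implies (F$\R$) for finitely generated
groups. Minasyan~\cite{Mi} (see also \cite{DM}) gave counterexamples which are
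not finitely presented, and the preprint~\cite{Du} asserts a positive answer
for finitely presented groups. Behind this question lies a natural
expectation. An action of a finitely presented group is resolved by a measured
foliation on a finite complex, and its weights satisfy finitely many linear
equations. One might therefore hope that the set of actions is described by
rational polyhedra.

We show that the only restriction is computability. Two definitions are needed
to say this precisely. Write
$\Delta^{n-1}=\{y\in[0,1]^n\mid \sum y_l=1\}$.

\begin{defn}[Length set]
Let $M=(g_1,\dots,g_n)$ be a tuple in a group $G$. An action of $G$ on an
$\R$-tree in which some $g_l$ is hyperbolic \emph{realizes} the point of
$\Delta^{n-1}$ proportional to $(\ell(g_1),\dots,\ell(g_n))$. The
\emph{length set} $\mathcal L(G,M)$ is the set of points realized by all such
actions. The tuple $M$ is \emph{filling} if some $g_l$ is hyperbolic in every
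nontrivial action.
\end{defn}

Every finitely generated group has a filling tuple, formed by the generators
and their pairwise products. The length set of a filling tuple is a coordinate
projection of the compact space of projectivized length functions of Culler
and Morgan~\cite{CM}.

\begin{defn}[Effectively closed set]
A \emph{box} is a product of $n$ closed intervals, possibly degenerate, with
rational endpoints. A compact set $\C\subset\R^n$ is \emph{effectively closed}
if the set of boxes disjoint from $\C$ is recursively enumerable. A sequence
of such sets is \emph{uniformly} effectively closed if a single algorithm does
the enumeration for all of its terms.
\end{defn}

Rational polyhedra, round balls, the middle-thirds Cantor set and the
Mandelbrot set are all effectively closed. Our main result is the following.

\begin{thm}\label{A}
For a subset $\C\subseteq\Delta^{n-1}$ the following are equivalent:
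\begin{enumerate}
\item $\C$ is effectively closed;
\item $\C=\mathcal L(G,M)$ for a finitely presented group $G$ and a filling
tuple $M$.
\end{enumerate}
Moreover, $G$ can be chosen torsion-free and hyperbolic, and such that the
points of $\C$ realized on simplicial trees are exactly its rational points.

The length sets of arbitrary tuples in finitely presented groups are exactly
the unions of uniformly effectively closed sequences of subsets of
$\Delta^{n-1}$.
\end{thm}

The same method describes the actions with a fixed end. Such an action of $G$
defines a character $\chi\colon G\to\R$, where $\chi(g)$ is the amount by which
$g$ shifts a ray towards the end. Suppose that $G$ is finitely generated with
first Betti number $n\ge1$. A basis of $\Hom(G,\Z)$ identifies the nonzero
characters, up to positive multiples, with the sphere
$S^{n-1}=\partial[-1,1]^n$. Let $\Sigma^c(G)\subseteq S^{n-1}$ be the set of
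characters of actions with a fixed end and no invariant line. Brown~\cite{Br}
proved that $\Sigma^c(G)$ is the complement of the Bieri--Neumann--Strebel
invariant $\Sigma(G)$ of~\cite{BNS}. Some conventions insert the antipodal map
here, which has no effect on what follows.

The set $\Sigma^c(G)$ is a rational polyhedron for metabelian
groups~\cite{BG}, for $3$-manifold groups~\cite{BNS} and for several other
classes~\cite{Ki}. Finitely presented groups of piecewise linear
homeomorphisms for which it contains isolated irrational points were found
in~\cite{BNS}. We know of no earlier finitely presented example where it is
not a polyhedron.

\begin{thm}\label{B}
A subset of $S^{n-1}$ equals $\Sigma^c(G)$ for some finitely presented group
$G$ with first Betti number $n$ if and only if it is effectively closed. The
group can be chosen torsion-free and hyperbolic.
\end{thm}

These theorems have the following consequences.

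\begin{cor}\label{C}\mbox{}
\begin{enumerate}
\item There is a torsion-free hyperbolic group without property
\textup{(F$\R$)} such that no nontrivial action of it on an $\R$-tree has a
computable length function.
\item A number $\alpha>0$ is computable if and only if some finitely presented
group without property \textup{(F$\R$)} has elements $g,h$ with
$\ell(g)=\alpha\ell(h)>0$ in every nontrivial action.
\item There is a torsion-free hyperbolic group whose space of projectivized
length functions has uncountably many components, and one whose invariant
$\Sigma(G)$ is a round disc in $S^2$.
\item The finite presentations of groups with property \textup{(F$\R$)} form a
recursively enumerable set. Those of groups with property \textup{(FA)} form a
$\Pi^0_2$-complete set.
\end{enumerate}
\end{cor}

An irrational $\alpha$ in (2) forces property (FA), so the assertion of
\cite{Du} quoted above cannot hold. The situation resembles the theory of
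tilings, where finitely many local rules can force aperiodicity and can also
simulate any effectively closed system~\cite{Ho}.

The proof has two stages. First we attach to each small cube of characters
some elements that fix long segments whenever the character of the action lies
far from that cube. Higman's embedding theorem reduces the infinitely many
relations involved to finitely many. This gives Theorem~\ref{B}. Then we
adjoin a reflection and three small cancellation relators, which destroy all
unwanted actions. That the wanted actions survive follows from a result on
quotients of $\R$-trees by groups of rotations whose centers may be dense.

\section{The main technical tools}

We use the following facts about $\R$-trees without further reference; see
\cite{CM,Ch}. Finitely many pairwise intersecting subtrees have a common
point. If $g$, $h$ and $gh$ are elliptic, then $g$ and $h$ have a common fixed
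point. The same is true of commuting elliptic isometries. Isometries of finite
order are elliptic.

We begin with two lemmas on equations over groups. The first is the
Higman--Neumann--Neumann construction. For $j\ge0$ put
\[
\kappa_j(x,y,t)=t\,(x^jyx^{-j})\,t^{-1}\,(x^jyx^{-j})^{-1}.
\]

\begin{lem}\label{hnn}
Let $h_0,h_1,\dots$ be elements of a group $Y$. Then some group containing $Y$
has elements $x,y,t$ with $\kappa_j(x,y,t)=h_j$ for all $j$. Moreover, the six
elements $x^{\pm1},y^{\pm1},t^{\pm1}$ are distinct and lie outside $Y$.
\end{lem}

\begin{proof}
In $Y\ast F(x,y)$ the families $(x^jyx^{-j})_j$ and $(h_jx^jyx^{-j})_j$ are
both free bases of the subgroups they generate, as the retraction to $F(x,y)$
shows. Take the HNN extension in which $t$ conjugates the first family to the
second.
\end{proof}

The next lemma is a form of Higman's embedding theorem~\cite{Hi}. The device
in the first half of its proof is familiar from the theory of existentially
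closed groups; see~\cite{HS}.

\begin{lem}\label{higman}
Let $\mathcal W$ be a recursively enumerable set of equations, without
coefficients, in finitely many variables $\mathbf u=(u_1,\dots,u_p)$. There is
a finite system $E(\mathbf u;\mathbf q)$ of equations without coefficients, in
$\mathbf u$ and further variables $\mathbf q$, with the following properties.
\begin{enumerate}
\item If $E(\mathbf u;\mathbf q)$ holds in a group $Y$, then $\mathbf u$
satisfies $\mathcal W$, and the $u_i$ have a common fixed point in every
action of $Y$ on an $\R$-tree.
\item If a tuple $\mathbf u$ in a group $Y$ satisfies $\mathcal W$, then
$E(\mathbf u;\mathbf q)$ holds for some tuple $\mathbf q$ in some group
containing $Y$.
\end{enumerate}
For a uniformly enumerable sequence $(\mathcal W_e)$, the system $E$ can be
computed from~$e$.
\end{lem}

\begin{proof}
By Higman's theorem $R=\langle\mathbf u\mid\mathcal W\rangle$ embeds in a
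finitely presented group $H$. Let $u_i'$ be a word in the generators of $H$
representing $u_i$. The tuple $\mathbf q$ consists of the generators of $H$, a
letter $t$, and letters $z_g,s_g,s_g'$ for each word $g$ of the form $u_i$ or
$u_iu_j$. The system $E$ consists of the relations of $H$ and the equations
\begin{gather*}
[u_i',u_j]=1,\qquad tu_i't^{-1}=u_i'u_i,\\
[g,z_g]=1,\qquad s_gz_gs_g^{-1}=z_g^2,\qquad s_g'(gz_g)s_g'^{-1}=(gz_g)^2.
\end{gather*}

Suppose that $E$ holds and that $W=1$ is an equation in $\mathcal W$. Then
$W(\mathbf u')=1$, and so
$1=tW(\mathbf u')t^{-1}=W(\mathbf u')W(\mathbf u)=W(\mathbf u)$. An isometry
conjugate to its square is elliptic. Hence $z_g$ and $gz_g$ are elliptic, and
since they commute, so is $g$. Thus all $u_i$ and $u_iu_j$ are elliptic, which
proves (1).

In (2) we are given a homomorphism $R\to Y$. Its graph and $1\times R$ are
isomorphic subgroups of $Y\times H$, so an HNN extension provides $t$. For
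each $g$, take the direct product with an infinite cyclic group
$\langle z_g\rangle$. Both $z_g$ and $gz_g$ have infinite order, so two more
HNN extensions provide $s_g$ and $s_g'$.

For the last assertion, apply the construction of Lemma~\ref{hnn} to the free
product of the groups $\langle\mathbf u\mid\mathcal W_e\rangle$ and a list of
their generators. The result is $3$-generated and recursively presented. Embed
it in a finitely presented group $H$. This one group serves for all $e$, and
the words $u_i'$ are computable from $e$.
\end{proof}

We turn to quotients of trees. A \emph{direction} at a point $p$ of an
$\R$-tree $X$ is a component of $X-\{p\}$.

\begin{defn}[System of lines]
Let $H$ act on an $\R$-tree $X$, and consider an $H$-invariant family of lines
in $X$. The \emph{link} $\Gamma_p$ is the graph whose vertices are the
directions at $p$, two of them being adjacent if a line of the family meets
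both. The family is a \emph{system of lines} if all links are connected and
every segment is a finite union of segments contained in lines of the family.

For $x,y\ne p$ we write $\angle_p(x,y)$ for the distance in $\Gamma_p$ between
the directions containing $x$ and $y$.
\end{defn}

The following statement is in the spirit of the rotating families of
\cite{DGO} and the spinning families of~\cite{CMM}. Here the orbit of the
center may be dense, so we give a direct proof.

\begin{prop}\label{rot}
Let a countable group $H$ act on an $\R$-tree $X$ with a system of lines. Let
$o\in X$, and let $Z$ be a normal subgroup of the stabilizer of $o$. Suppose
that every $z\in Z-\{1\}$ moves every vertex of $\Gamma_o$ a distance at least
$3$. Let $\mathcal N$ be the normal closure of $Z$ in $H$.

Then $X/\mathcal N$, with the quotient metric, is an $\R$-tree, and every line
of the system embeds in it isometrically. If $X$ is simplicial and $o$ is a
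vertex, then $X/\mathcal N$ is simplicial.
\end{prop}

\begin{proof}
Call the points $p=ho$ \emph{apices}, and put $Z_p=hZh^{-1}$. Fix a line $L$
of the system and a point $x_0\in L$ which is not an apex. For an apex $p$ let
$\delta_p$ be the direction containing $x_0$. From each $Z_p$-orbit of
directions at $p$ choose one that is nearest to $\delta_p$ in $\Gamma_p$, and
let $\Theta_p$ be the set of chosen directions. By hypothesis $\Theta_p$
contains $\delta_p$ and all of its neighbors.

Let $D$ be the set of points $y$ such that, for each apex $p\in(x_0,y)$, the
direction at $p$ containing $y$ lies in $\Theta_p$. This is a subtree
containing $L$. At an apex $p\in D$, every direction that meets $D$ lies in
$\Theta_p$. Let $\mathcal N_D$ be generated by the groups $Z_p$ with $p\in D$.

\medskip\noindent{\bf Claim 1.} Every $\mathcal N_D$-orbit meets $D$.

Call $p\in(x_0,y)$ a \emph{corner} of $y$ if $\angle_p(x_0,y)\ge2$. There are
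finitely many corners, so we may put
\[
\varepsilon(y)=\sum_{p\in(x_0,y)}\bigl(\angle_p(x_0,y)-1\bigr).
\]
If $y\notin D$, the apices at which the condition defining $D$ fails are
corners. Let $p$ be the first of them, so that $p\in D$, and let $c(y)$ be the
number of corners in $[p,y)$. For $y\in D$ put $c(y)=0$.

Choose $y$ in a given orbit so that $(\varepsilon(y),c(y))$ is
lexicographically minimal, and suppose that $y\notin D$. Let $p$ be as above
and let $\delta$ be the direction at $p$ containing $y$. Choose $z\in Z_p$
with $z\delta\in\Theta_p$.

If $z\delta\ne\delta_p$, then $[x_0,zy]=[x_0,p]\cup z[p,y]$. The angle at $p$
does not increase and the other angles are unchanged. Thus
$\varepsilon(zy)\le\varepsilon(y)$ and $c(zy)<c(y)$, a contradiction.

If $z\delta=\delta_p$, then $p$ contributes at least $2$ to $\varepsilon(y)$.
The segments $[x_0,p]$ and $z[p,y]$ now overlap in a segment $[q,p]$ with
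$q\ne p$, and $[x_0,zy]=[x_0,q]\cup[q,zy]$. The only possible new angle is at
$q$, where
\[
\angle_q(x_0,zy)-1\le
\bigl(\angle_q(x_0,y)-1\bigr)+\bigl(\angle_{z^{-1}q}(x_0,y)-1\bigr)+1
\]
by the triangle inequality. The points $q$, $p$, $z^{-1}q$ are distinct, so
$\varepsilon(zy)<\varepsilon(y)$, again a contradiction. This proves Claim~1.

It follows that every $Z_p$ is conjugate under $\mathcal N_D$ to one with
$p\in D$. Hence $\mathcal N=\mathcal N_D$.

\medskip\noindent{\bf Claim 2.} If $x,y\in D$ and $k\in\mathcal N$, then
$d(x,ky)\ge d(x,y)$.

Write $k=z_1\cdots z_m$, where $z_i\in Z_{p_i}-\{1\}$, $p_i\in D$ and
$p_i\ne p_{i+1}$. Consider the broken path through the points
\[
x,\quad p_1,\quad z_1p_2,\quad\dots,\quad z_1\cdots z_{m-1}p_m,\quad ky.
\]
Only its first and last segments can be degenerate. Where two nondegenerate
segments meet, their directions are a translate of a pair $\delta,z_i\delta'$
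with $\delta,\delta'\in\Theta_{p_i}$. These are different, because $Z_{p_i}$
acts freely on directions and $\Theta_{p_i}$ meets each orbit once. So the
path is a geodesic, and
\[
d(x,ky)=d(x,p_1)+d(p_1,p_2)+\dots+d(p_m,y)\ge d(x,y).
\]

By the two claims, $D\to X/\mathcal N$ is an isometry. In the simplicial case
no apex is interior to an edge, so $D$ is a union of edges.
\end{proof}

Finally, we record the passage to hyperbolic groups.

\begin{rem}\label{rips}
By Ollivier and Wise~\cite{OW}, every finitely presented group $G$ is the
quotient of a torsion-free hyperbolic group $\widehat G$ by a normal subgroup
with Kazhdan's property (T). This subgroup has finite abelianization and has
property (F$\R$) \cite[Chapter~6]{HV}. So
$\Hom(\widehat G,\Z)=\Hom(G,\Z)$, and every action of $\widehat G$ on an
$\R$-tree has a nonempty invariant subtree on which it factors through $G$.
Consequently $\Sigma^c(\widehat G)=\Sigma^c(G)$. Likewise, a lift of a filling
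tuple is filling and has the same length set, with the same points realized on
simplicial trees. It therefore suffices to construct finitely presented groups
in Theorems~\ref{A} and~\ref{B}.
\end{rem}

\section{Groups acting with a fixed end}

Let $A=\Z^n$, written additively, with basis $e_1,\dots,e_n$. We identify a
character $\chi\colon A\to\R$ with the vector $(\chi(e_1),\dots,\chi(e_n))$.
In a group containing $A$, the conjugate $aga^{-1}$ of $g$ by $a\in A$ is
denoted by ${}^ag$.

\begin{prop}\label{main}
Let $b\in A$, and let $\C$ be an effectively closed subset of
$\{\chi\in[-1,1]^n\mid\chi(b)=1\}$. There is a finitely presented group $B$
which contains $A$ as a retract, is generated by $A$ and three elements
$v_1,v_2,v_3$, and has the following properties.
\begin{enumerate}
\item In every action of $B$ on an $\R$-tree, the elements $v_i$ and
${}^{e_l}v_i$, for all $i$ and $l$, have a common fixed point.
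\item Let $B$ act on an $\R$-tree, and suppose that $A$ translates an oriented
line $L$ by a character $\psi\ne0$ which is not a positive multiple of a point
of $\C$. Then each $v_i$ fixes a ray of $L$ going to the negative end.
\item Let $\chi\in\C$ and $\Lambda=\chi(A)\le\R$. There are a countable group
$U\rtimes\Lambda$, a homomorphism $B\to U\rtimes\Lambda$ extending $\chi$, and
a function $\|\cdot\|\colon U\to\R\cup\{-\infty\}$ satisfying
\[
\|1\|=-\infty,\quad \|g^{-1}\|=\|g\|,\quad
\|gh\|\le\max\{\|g\|,\|h\|\},\quad \|{}^\lambda g\|=\|g\|+\lambda .
\]
The images of the $v_i^{\pm1}$ are six distinct elements of $U$ of norm $0$.
If $\chi$ is rational, all finite norms lie in $\Lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
{\bf The presentation.} Subdivide $\sigma_0=[-1,1]^n$ into $2^n$ closed cubes
of half the size, called its \emph{children}, and continue indefinitely. We
refer to the resulting sets as \emph{cubes}, and order the children of each
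cube lexicographically. For a cube $\sigma$ put
\[
S_\sigma=\{a\in A\mid \chi(a)\le1\text{ for all }\chi\in\sigma\}.
\]
This set contains $0$, and membership in it is decidable. Using a computable
bijection, re-index the words $\kappa_j$ of Lemma~\ref{hnn} as
$\kappa_{i,\sigma,a}$, where $i\in\{1,2,3\}$, $\sigma$ is a cube and $a\in A$.

Let $\mathbf u_0,\dots,\mathbf u_n$ be triples of variables, and let
$\mathcal W$ consist of the following equations:
\begin{align*}
\kappa_{i,\sigma,a}(\mathbf u_l)&=\kappa_{i,\sigma,a+e_l}(\mathbf u_0)
 &&\text{if $1\le l\le n$ and $a,\,a+e_l\in S_\sigma$},\tag{W1}\\
\kappa_{i,\sigma,0}(\mathbf u_0)&=\textstyle\prod_\tau\kappa_{i,\tau,0}(\mathbf u_0)
 &&\text{where $\tau$ runs over the children of $\sigma$},\tag{W2}\\
\kappa_{i,\sigma,0}(\mathbf u_0)&=1
 &&\text{if $\sigma\cap\C=\emptyset$}.\tag{W3}
\end{align*}
Since $\C$ is effectively closed, $\mathcal W$ is recursively enumerable. Let
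$E(\mathbf u_0,\dots,\mathbf u_n;\mathbf q)$ be the finite system given by
Lemma~\ref{higman}.

The group $B$ is generated by $A$, two triples $\mathbf v=(v_1,v_2,v_3)$ and
$\mathbf k$, and the tuple $\mathbf q$. Let $c_1,\dots,c_r$ be the entries of
$(\mathbf k,\mathbf q)$. The relations are those of $A$ together with
\[
E(\mathbf k,{}^{e_1}\mathbf k,\dots,{}^{e_n}\mathbf k;\mathbf q),\qquad
v_i=\kappa_{i,\sigma_0,0}(\mathbf k),\qquad
{}^{-5b}c_j=\kappa_j(\mathbf v)\quad(1\le j\le r).
\]
This presentation is finite. Killing $\mathbf v,\mathbf k,\mathbf q$ defines a
retraction to $A$. The last relations show that $A$ and $\mathbf v$ generate
$B$. Property (1) follows from Lemma~\ref{higman}(1), because
$v_i\in\langle\mathbf k\rangle$.

\medskip\noindent{\bf Proof of (2).} Put
$x_{i,\sigma,a}=\kappa_{i,\sigma,a}(\mathbf k)\in B$. These elements all fix a
point $p$ fixed by $\mathbf k$. Identify $L$ with $\R$, and let $\bar p$ be
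the projection of $p$ to $L$.

Suppose that $a$ is joined to $0$ by a path in $S_\sigma$ with steps
$\pm e_l$. By (W1) we have ${}^ax_{i,\sigma,0}=x_{i,\sigma,a}$. Hence
$x_{i,\sigma,0}$ fixes both $p$ and its translate by $-a$. If $\psi(a)>0$, it
therefore fixes the segment $[\bar p-\psi(a),\bar p]$ of $L$.

Let $m>0$ and $\chi\in\C$. Since $\psi$ is not a positive multiple of $\chi$,
there is $a\in A$ with $\chi(a)<0$ and $\psi(a)>m$. Write $a$ as a sum of
steps $\pm e_l$, and put first those steps on which $\chi\le0$. Then
$\chi\le0$ at every vertex of the resulting path from $0$ to $a$. So $\chi$
has an open neighborhood $O_\chi$ such that this path lies in $S_\sigma$ for
every cube $\sigma\subseteq O_\chi$.

The sets $O_\chi$ and the complement of $\C$ form an open cover of $\sigma_0$.
For large $d$, each cube $\sigma$ of the $d$-th subdivision lies in a member
of this cover. Then $x_{i,\sigma,0}$ either fixes $[\bar p-m,\bar p]$ by the
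above, or is trivial by (W3). By (W2), $v_i$ is a product of these elements.
Thus $v_i$ fixes $[\bar p-m,\bar p]$ for every $m$.

\medskip\noindent{\bf Proof of (3).} Choose a sequence
$\beta=(\sigma_0,\sigma_1,\dots)$ of cubes containing $\chi$, each a child of
the preceding one. Note that $\Z\le\Lambda$, since $\chi(b)=1$.

We define $U$ by a presentation. For each $\lambda\in\Lambda$ it has tuples of
generators $\mathbf v_\lambda=(v_{1,\lambda},v_{2,\lambda},v_{3,\lambda})$,
$\mathbf k_\lambda$ and $\mathbf q_\lambda$. We give them the \emph{levels}
$\lambda$, $\lambda+2$ and $\lambda+4$, respectively. Each tuple has its own
\emph{block} of relations:
\begin{align*}
&\kappa_j(\mathbf v_\lambda)=\text{the $j$-th entry of }
 (\mathbf k_{\lambda-5},\mathbf q_{\lambda-5})\qquad(1\le j\le r),
 \tag{V$_\lambda$}\\
&\kappa_{i,\sigma,a}(\mathbf k_\lambda)=
 \begin{cases}
 v_{i,\lambda+\chi(a)}&\text{if $\sigma\in\beta$ and $a\in S_\sigma$},\\
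 1&\text{otherwise},
 \end{cases}\tag{K$_\lambda$}\\
&E(\mathbf k_\lambda,\mathbf k_{\lambda+\chi(e_1)},\dots,
 \mathbf k_{\lambda+\chi(e_n)};\mathbf q_\lambda).\tag{Q$_\lambda$}
\end{align*}
We have $\chi(e_l)\le1$, and $\chi(a)\le1$ whenever $\sigma\in\beta$ and
$a\in S_\sigma$. Hence each block involves, besides its own tuple, only
generators of strictly smaller level.

The group $\Lambda$ acts on $U$ by shifting indices. Sending $a$ to $\chi(a)$
and $\mathbf v,\mathbf k,\mathbf q$ to $\mathbf v_0,\mathbf k_0,\mathbf q_0$
defines a homomorphism $B\to U\rtimes\Lambda$. Let $\|g\|$ be the infimum of
the numbers $s$ such that $g$ is a word in generators of level at most $s$.
The displayed properties of $\|\cdot\|$ are clear, and so is the assertion
about rational $\chi$. It remains to establish the following.

\medskip\noindent{\bf Claim.} The six elements $v_{i,0}^{\pm1}$ of $U$ are
distinct, and none is a word in generators of negative level.

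Observe first that the blocks (K$_\lambda$) and (K$_{\lambda+\chi(e_l)}$),
$1\le l\le n$, imply that the tuple
$(\mathbf k_\lambda,\mathbf k_{\lambda+\chi(e_1)},\dots,
\mathbf k_{\lambda+\chi(e_n)})$ satisfies $\mathcal W$. Indeed, both sides of
(W1) equal $v_{i,\lambda+\chi(a+e_l)}$ if $\sigma\in\beta$, and equal $1$
otherwise. Equation (W2) holds because a cube in $\beta$ has exactly one child
in $\beta$, and any other cube has none. Equation (W3) holds because every
cube in $\beta$ meets $\C$.

An equality violating the Claim would follow from a finite set $\Phi$ of
blocks. Enlarge $\Phi$ so that it contains (V$_0$) and, with each
(Q$_\lambda$), the $n+1$ blocks just listed. We construct a group in which the
blocks of $\Phi$ hold and the equality fails.

Start with the trivial group, and give the value $1$ to every tuple whose
block is not in $\Phi$. Treat the blocks of $\Phi$ in order of nondecreasing
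level. When a block is reached, all generators in it other than its own tuple
already have values. We enlarge the group and choose values for that tuple so
that the block holds. For (V$_\lambda$) and (K$_\lambda$) this is possible by
Lemma~\ref{hnn}. For (Q$_\lambda$) it is possible by Lemma~\ref{higman}(2) and
the observation above.

When (V$_0$) is reached, all generators of negative level have values in the
group $Y$ built so far. Lemma~\ref{hnn} gives the $v_{i,0}^{\pm1}$ six
distinct values outside $Y$. So the equality fails, and the Claim follows.
\end{proof}

\begin{rem}\label{tree}
The function in Proposition~\ref{main}(3) defines a tree in the usual
way~\cite{Br}. Let $X_\chi$ be the metric quotient of $U\times\R$ for the
pseudometric
\[
d\bigl((g,s),(h,t)\bigr)=2\max\{s,t,\|g^{-1}h\|\}-s-t.
\]
It is an $\R$-tree, obtained from the lines $\{g\}\times\R$ by identifying
$(g,s)$ with $(h,s)$ for $s\ge\|g^{-1}h\|$. The group $U$ acts by left
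multiplication, and $\lambda(g,s)=({}^\lambda g,s+\lambda)$. The upper end is
fixed. We identify $L=\{1\}\times\R$ with $\R$. Then $A$ translates $L$ by
$\chi$, and $v_i^{\pm1}L\cap L=[0,\infty)$. In particular $B$ has no invariant
line. If $\chi$ is rational, $X_\chi$ is simplicial, with vertices at the
heights in $\Lambda$.
\end{rem}

\medskip\noindent{\em Proof of Theorem~\ref{B}.}
Let $\C\subseteq S^{n-1}$ be effectively closed. Apply Proposition~\ref{main}
to the intersection of $\C$ with each of the $2n$ faces of the cube, with
$b=\pm e_l$. Let $G$ be the free product of the resulting groups amalgamated
over $A$. It is finitely presented, and it retracts onto $A$ and onto each
factor. It is generated by $A$ and the elements $v_i$ of the various factors.
By Proposition~\ref{main}(1), applied to actions by translations on $\R$,
every character vanishes on these elements. So $\Hom(G,\Z)=\Hom(A,\Z)$.

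Remark~\ref{tree} shows that $\C\subseteq\Sigma^c(G)$. Conversely, let $G$ act
with a fixed end and with character $\psi\in S^{n-1}-\C$. Then $A$ translates
by $\psi$ a line $L$ oriented towards the fixed end. By
Proposition~\ref{main}(2) each $v_i$ fixes a ray going to the other end of
$L$. As it also fixes the positive end, it fixes $L$. Thus $L$ is invariant.
We conclude that $\Sigma^c(G)=\C$, and Remark~\ref{rips} gives a hyperbolic
example.

Now let $G$ be any finitely presented group, with a finite symmetric
generating set $S$. We use the $\Sigma^1$-criterion
\cite[Theorem~A3.1]{St}. It states that $\chi\in\Sigma(G)$ if and only if
there are $t\in S$ with $\chi(t)>0$ and, for each $s\in S$, a word $W_s$
representing $t^{-1}st$, such that
\[
\chi(tW')>\min\{0,\chi(s)\}\quad\text{for every prefix $W'$ of $W_s$}.
\]
The possible choices of $t$ and $(W_s)$ can be enumerated. Each defines an
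open set by finitely many rational linear inequalities. By compactness, a box
misses the complement of $\Sigma(G)$ in $S^{n-1}$ exactly when its
intersection with $S^{n-1}$ is covered by finitely many of these sets. For any
given finite collection this is decidable. Hence $\Sigma^c(G)$ is effectively
closed.\hfill$\Box$

\section{Groups acting on real trees}

Let $\C\subseteq\Delta^{n-1}$ be effectively closed. Let $B$ be the group of
Proposition~\ref{main} for $\C$ and $b=e_1+\dots+e_n$. Define the finitely
presented group
\[
G=\bigl\langle B,w\ \bigm|\ w^2=1,\ \ we_lw=e_l^{-1}\ (1\le l\le n),\ \
(v_iw)^{21}=1\ (1\le i\le3)\bigr\rangle ,
\]
and let $M=(e_1,\dots,e_n)$. The next two lemmas compute $\mathcal L(G,M)$.

\begin{lem}\label{force}
The tuple $M$ is filling and $\mathcal L(G,M)\subseteq\C$.
\end{lem}

\begin{proof}
Let $G$ act on an $\R$-tree.

\medskip\noindent{\bf Case 1.} Suppose that all $e_l$ are elliptic. We check
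that any two of the generators $e_l,v_i,w$ have a common fixed point. The
$e_l$ commute with each other, and the $v_i$ have a common fixed point by
Proposition~\ref{main}(1). The elements $w$, $e_lw$ and $v_iw$ have finite
order, which deals with the pairs containing $w$. Finally,
Proposition~\ref{main}(1) gives a point $x$ such that $x$ and $e_l^{-1}x$ lie
in $\Fix(v_i)$. The midpoint of these two points is fixed by $v_i$ and by
$e_l$. Therefore the action is trivial.

\medskip\noindent{\bf Case 2.} Suppose that some $e_l$ is hyperbolic. Then $A$
translates the axis $L$ of $e_l$ by a character $\psi\ne0$, and $w$ acts on
$L$ as a reflection. Assume that neither $\psi$ nor $-\psi$ is a positive
multiple of a point of $\C$. Apply Proposition~\ref{main}(2) with both
orientations of $L$. It shows that $v_1$ fixes $L$ pointwise. Then
$(v_1w)^{21}$ acts on $L$ as a reflection, which is absurd. So the vector of
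lengths $\ell(e_l)=|\psi(e_l)|$ is proportional to a point of $\C$.
\end{proof}

\begin{lem}\label{realize}
Every $\chi\in\C$ is realized by an action of $G$. If $\chi$ is rational, the
action can be chosen simplicial.
\end{lem}

\begin{proof}
Let $U\rtimes\Lambda$ act on $X=X_\chi$ as in Remark~\ref{tree}. We keep the
names $v_i$ for the images of these elements in $U$. Let
$\Lambda\rtimes\langle w\rangle$ act on $L=\R$ with $w(s)=-s$, and put
\[
H=(U\rtimes\Lambda)\ast_\Lambda(\Lambda\rtimes\langle w\rangle).
\]
Let $T$ be the Bass--Serre tree of this amalgam. Place copies of $X$ and of
$L$ at the two kinds of vertices of $T$. Glue them equivariantly along the
edges of $T$, using the inclusion $L\subset X$. Since we glue along closed
subtrees in the pattern of a tree, the result is an $\R$-tree $\widehat X$
with an action of $H$. Each segment of $\widehat X$ is covered by finitely
many copies of $X$. The vertices of $T$ whose trees contain a given point form
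a subtree of $T$. The same holds for those whose trees contain an initial
segment of a given direction.

The translates of $L$ form a system of lines in $X$. Indeed, each segment is
covered by two of them, and each link is a star centered at the upward
direction. It follows that the translates of $L$ form a system of lines in
$\widehat X$.

Let $o=0\in L$, and let $\delta_+,\delta_-$ be the two directions of $L$ at
$o$. The stabilizer of $o$ in $U\rtimes\Lambda$ is
$U_0=\{g\in U\mid\|g\|\le0\}$. Let $P$ be the stabilizer of $o$ in $H$, and
let $T_o$ be the subtree of $T$ spanned by the vertices whose trees contain
$o$. The groups $U_0$ and $\langle w\rangle$ act transitively on the edges of
$T_o$ at the two ends of the base edge. No nontrivial element of $\Lambda$
fixes $o$. Hence
\[
P=U_0\ast\langle w\rangle ,
\]
with Bass--Serre tree $T_o$. The directions at $o$ in $X$ are $\delta_+$ and
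the $U_0$-translates of $\delta_-=w\delta_+$. So $P$ is transitive on the
vertices of the link $\Gamma_o$ in $\widehat X$.

Let $Z$ be the normal closure in $P$ of the three elements $(v_iw)^{21}$.

\medskip\noindent{\bf Claim.} Every $z\in Z-\{1\}$ moves every vertex of
$\Gamma_o$ a distance at least $3$.

Since $Z$ is normal in $P$, it suffices to consider the vertex $\delta_+$.
Write $V=\{v_i^{\pm1}\}$. The symmetrized set of relators over the free
product $P$ consists of the elements $g(wv)^{21}g^{-1}$ with $g\in U_0$ and
$v\in V$. Each has at least $42$ syllables. As the six elements of $V$ are
distinct, each relator is determined by its first three syllables. So pieces
have at most three syllables, and condition $C'(1/6)$ holds. By Greendlinger's
lemma for free products \cite[Theorem~V.9.3]{LS}, the normal form
\[
z=g_0wg_1w\cdots wg_k\qquad(g_j\in U_0,\ \ g_j\ne1\text{ for }0<j<k)
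\]
contains more than half of a cyclically reduced relator. In particular
$g_m,\dots,g_{m+5}\in V$ for some $m$ with $1\le m$ and $m+5\le k-1$.

For $0\le j<k$ put $L_j=g_0wg_1\cdots wg_jL$, and let $\varepsilon_j$ be the
edge of $\Gamma_o$ defined by $L_j$. The lines $L_j$ are the gluing lines met,
in this order, along the geodesic of $T$ from the vertex of $X$ to that of
$zX$. Each edge of $\Gamma_o$ comes from a single copy of $X$. A direction
that occurs in copies on both sides of the $j$-th gluing line is an endpoint
of $\varepsilon_j$. Therefore every path from $\delta_+$ to $z\delta_+$ in
$\Gamma_o$ meets every $\varepsilon_j$. Also, a common endpoint of
$\varepsilon_i$ and $\varepsilon_j$ is an endpoint of all the edges listed
between them.

Suppose that $g_j,g_{j+1}\in V$. The triple $(L_{j-1},L_j,L_{j+1})$ is a
translate, by an element of $P$, of $(g_j^{-1}L,\,L,\,wg_{j+1}L)$. The first
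of these lines meets $L$ in $[0,\infty)$ and the last meets it in
$(-\infty,0]$. So $\varepsilon_{j-1}$ and $\varepsilon_{j+1}$ meet
$\varepsilon_j$ in different endpoints, and hence are disjoint. Consequently
the four edges
\[
\varepsilon_{m-1},\quad\varepsilon_{m+1},\quad\varepsilon_{m+3},\quad
\varepsilon_{m+5}
\]
are pairwise disjoint. A path meeting all of them has length at least $3$.
This proves the Claim.

Let $\mathcal N$ be the normal closure of $Z$ in $H$. By
Proposition~\ref{rot}, $H/\mathcal N$ acts on the $\R$-tree
$\widehat X/\mathcal N$, and $L$ embeds isometrically in this tree. The
homomorphism $B\to U\rtimes\Lambda$ extends to $G\to H/\mathcal N$. In the
resulting action of $G$, the element $e_l$ translates $L$ by $\chi(e_l)$, so
the action realizes $\chi$. If $\chi$ is rational, then $\widehat X$ is
simplicial with $o$ as a vertex, and the quotient is simplicial as well.
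\end{proof}

The converse is an effective version of the compactness theorem of Culler and
Morgan~\cite{CM}.

\begin{lem}\label{eff}
Let $M=(g_1,\dots,g_n)$ be a tuple in a finitely presented group $G$. Then
$\mathcal L(G,M)$ is the union of a uniformly effectively closed sequence. If
$M$ is filling, it is effectively closed.
\end{lem}

\begin{proof}
Let $S$ be a finite generating set. For an action of $G$ let $\mu$ be the
maximum of the numbers $\ell(s)$ and $\ell(st)$ with $s,t\in S$. The action is
nontrivial exactly when $\mu>0$, and we then rescale so that $\mu=1$. Let
$X_s$ be the axis or the fixed set of $s$. If $X_s\cap X_t=\emptyset$, then
$\ell(st)=\ell(s)+\ell(t)+2d(X_s,X_t)$. So the closed $1/4$-neighborhoods of
the $X_s$ intersect pairwise, and hence have a common point $x$. This point
satisfies $d(x,sx)\le2$ for all $s\in S$.

Put $|g|=d(x,gx)$ for $g$ in the free group on $S$, and
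$(g,h)=\frac12(|g|+|h|-|g^{-1}h|)$. Then $\ell(g)=\max\{0,|g^2|-|g|\}$, and
the following conditions hold:
\begin{gather*}
|1|=0,\qquad |g^{-1}|=|g|,\qquad (g,h)\ge\min\{(g,f),(h,f)\},\\
|g|=|h|\text{ whenever $g=h$ in $G$},\qquad 0\le|g|\le2|g|_S,\qquad\mu=1.
\end{gather*}
Here $|g|_S$ is the word length. Conversely, by Chiswell's theorem
\cite[Theorem~2.4.6]{Ch}, every function satisfying these conditions comes
from an action of $G$ on an $\R$-tree.

The conditions form a recursively enumerable system of closed, rational,
piecewise linear constraints on a product of compact intervals. For $k\ge1$
let $\mathcal L_k$ be the compact set of points realized by solutions with
$\sum\ell(g_l)\ge1/k$. This inequality, and the requirement that the realized
point lie in a given box, are constraints of the same kind. By compactness,
the box misses $\mathcal L_k$ if and only if some finite subsystem has no
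solution. Solvability of a finite subsystem is decidable. So the
$\mathcal L_k$ are uniformly effectively closed, and their union is
$\mathcal L(G,M)$.

If $M$ is filling, the continuous function $\sum\ell(g_l)$ is positive on the
compact set of solutions. Hence $\mathcal L(G,M)=\mathcal L_k$ for some $k$.
\end{proof}

\medskip\noindent{\em Proof of Theorem~\ref{A}.}
The equivalence of (1) and (2) follows from Lemmas~\ref{force}, \ref{realize}
and~\ref{eff}. Simplicial actions can realize only rational points, and in our
group they realize all rational points of $\C$ by Lemma~\ref{realize}.
Remark~\ref{rips} gives a torsion-free hyperbolic group with the same
properties.

One half of the last assertion is contained in Lemma~\ref{eff}. For the other,
let $\C_1,\C_2,\dots\subseteq\Delta^{n-1}$ be uniformly effectively closed.
Put
\[
\C'=\{(0,\dots,0,1)\}\cup
\bigcup_{k\ge1}\bigl\{(y/k,\,1-1/k)\mid y\in\C_k\bigr\}\subseteq\Delta^n.
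\]
A box which misses $(0,\dots,0,1)$ can meet the $k$-th set in this union only
for $k$ below a computable bound. So $\C'$ is effectively closed. Realize it
by a filling tuple and delete the last entry. The shorter tuple has length set
$\bigcup_k\C_k$.\hfill$\Box$

\medskip\noindent{\em Proof of Corollary~\ref{C}.}
Identify $\Delta^1$ with $[0,1]$. For (1), apply Theorem~\ref{A} to a nonempty
effectively closed set without computable points. Such a set is obtained by
embedding in the middle-thirds Cantor set the space of infinite paths of a
computable infinite binary tree with no computable infinite path;
see~\cite{So}. Part (2) holds because a singleton is effectively closed if and
only if its point is computable. For (3), apply Theorem~\ref{A} to the Cantor
set, noting that the space of projectivized length functions maps continuously
onto the length set. Then apply Theorem~\ref{B} to the complement of an open
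round disc with rational center and radius.

We turn to (4). A group has (F$\R$) exactly when the system in the proof of
Lemma~\ref{eff} has no solution, and this is a recursively enumerable
condition. Now modify the system: require all $|g|$ and $(g,h)$ to be
integers, and replace the last two constraints by $0\le|g|\le K|g|_S$ and
$\mu\ge1$. By Chiswell's theorem for $\Z$-trees, the group has (FA) if and
only if the modified system has no solution for any integer $K$. For fixed $K$
this is again recursively enumerable. So (FA) is a $\Pi^0_2$ condition.

Let $(W_e)$ be the standard list of recursively enumerable sets. The set of
$e$ for which $W_e$ is infinite is $\Pi^0_2$-complete~\cite{So}. Put
\[
\C_e=\bigl\{y\in[0,1]\ \bigm|\ |y-1/\sqrt2|\le2^{-k}
\text{ for all integers }0\le k\le\#W_e\bigr\}.
\]
These sets are uniformly effectively closed, and $\C_e$ has no rational point
exactly when $W_e$ is infinite. By the last assertion of Lemma~\ref{higman},
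we can compute from $e$ the presentation of the group $G$ attached to $\C_e$
at the start of this section. By Lemmas~\ref{force} and~\ref{realize}, this
group has (FA) if and only if $W_e$ is infinite.\hfill$\Box$

\begin{rem}
The necessity of effective closedness in Theorems~\ref{A} and~\ref{B} used
only that the relations of $G$ can be enumerated. Thus finitely presented
groups, and even hyperbolic groups, have exactly the same length sets and
invariants $\Sigma$ as finitely generated recursively presented groups.

Theorem~\ref{A} describes the coordinate projections of the space of length
functions. It says nothing about their fibers, and we do not determine the
possible homeomorphism types of the whole space. The actions constructed here
have elements fixing rays, so they are not acylindrical. When $\C$ has no
rational point, \cite{BF} shows that no minimal nontrivial action of $G$ is
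stable.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BF} M.~Bestvina and M.~Feighn, \emph{Stable actions of groups on real
trees}, Invent. Math. \textbf{121} (1995), 287--321.

\bibitem{BG} R.~Bieri and J.~R.~J. Groves, \emph{The geometry of the set of
characters induced by valuations}, J. Reine Angew. Math. \textbf{347} (1984),
168--195.

\bibitem{BNS} R.~Bieri, W.~D. Neumann and R.~Strebel, \emph{A geometric
invariant of discrete groups}, Invent. Math. \textbf{90} (1987), 451--477.

\bibitem{Br} K.~S. Brown, \emph{Trees, valuations, and the
Bieri--Neumann--Strebel invariant}, Invent. Math. \textbf{90} (1987), 479--504.

\bibitem{Ch} I.~Chiswell, \emph{Introduction to $\Lambda$-trees}, World
Scientific, 2001.

\bibitem{CMM} M.~Clay, J.~Mangahas and D.~Margalit, \emph{Right-angled Artin
groups as normal subgroups of mapping class groups}, Compos. Math.
\textbf{157} (2021), 1807--1852.

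\bibitem{CM} M.~Culler and J.~W. Morgan, \emph{Group actions on $\R$-trees},
Proc. London Math. Soc. (3) \textbf{55} (1987), 571--604.

\bibitem{DGO} F.~Dahmani, V.~Guirardel and D.~Osin, \emph{Hyperbolically
embedded subgroups and rotating families in groups acting on hyperbolic
spaces}, Mem. Amer. Math. Soc. \textbf{245} (2017), no.~1156.

\bibitem{Du} M.~J. Dunwoody, \emph{Finitely presented groups acting on trees},
arXiv:1203.6019.

\bibitem{DM} M.~J. Dunwoody and A.~Minasyan, \emph{An (FA)-group that is not
(F$\R$)}, arXiv:1203.3317.

\bibitem{Fi} E.~Fioravanti, \emph{$\R$-trees and accessibility over
arc-stabilisers}, arXiv:2603.11116.

\bibitem{Gu1} V.~Guirardel, \emph{Approximations of stable actions on
$\R$-trees}, Comment. Math. Helv. \textbf{73} (1998), 89--121.

\bibitem{Gu2} V.~Guirardel, \emph{Actions of finitely generated groups on
$\R$-trees}, Ann. Inst. Fourier \textbf{58} (2008), 159--211.

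\bibitem{HV} P.~de la Harpe and A.~Valette, \emph{La propri\'et\'e (T) de
Kazhdan pour les groupes localement compacts}, Ast\'erisque \textbf{175}
(1989).

\bibitem{Hi} G.~Higman, \emph{Subgroups of finitely presented groups}, Proc.
Roy. Soc. London Ser. A \textbf{262} (1961), 455--475.

\bibitem{HS} G.~Higman and E.~Scott, \emph{Existentially closed groups},
Oxford University Press, 1988.

\bibitem{Ho} M.~Hochman, \emph{On the dynamics and recursive properties of
multidimensional symbolic systems}, Invent. Math. \textbf{176} (2009),
131--167.

\bibitem{KW} I.~Kapovich and R.~Weidmann, \emph{Acylindrical accessibility for
groups acting on $\R$-trees}, Math. Z. \textbf{249} (2005), 773--782.

\bibitem{Ki} D.~Kielak, \emph{The Bieri--Neumann--Strebel invariants via
Newton polytopes}, Invent. Math. \textbf{219} (2020), 1009--1068.

\bibitem{LS} R.~C. Lyndon and P.~E. Schupp, \emph{Combinatorial group theory},
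Springer, 1977.

\bibitem{Mi} A.~Minasyan, \emph{New examples of groups acting on real trees},
J. Topol. \textbf{9} (2016), 192--214.

\bibitem{OW} Y.~Ollivier and D.~T. Wise, \emph{Kazhdan groups with infinite
outer automorphism group}, Trans. Amer. Math. Soc. \textbf{359} (2007),
1959--1976.

\bibitem{Se} Z.~Sela, \emph{Acylindrical accessibility for groups}, Invent.
Math. \textbf{129} (1997), 527--565.

\bibitem{Sh} P.~B. Shalen, \emph{Dendrology of groups: an introduction},
Essays in group theory, Springer, 1987, 265--319.

\bibitem{So} R.~I. Soare, \emph{Turing computability: theory and
applications}, Springer, 2016.

\bibitem{St} R.~Strebel, \emph{Notes on the Sigma invariants},
arXiv:1204.0214.

\bibitem{W} R.~Weidmann, \emph{The Nielsen method for groups acting on trees},
Proc. London Math. Soc. (3) \textbf{85} (2002), 93--118.

\end{thebibliography}

\end{document}
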